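\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\K}{{\cal K}}
\newcommand{\Bir}{\mathop{\rm Bir}\nolimits}
\newcommand{\vol}{\mathop{\rm vol}\nolimits}
\begin{document}

\begin{center}
\large\bf Real Fano fibre spaces with a birationally rigid base
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
We prove that the birational geometry of a sufficiently twisted real Fano fibre space reduces to that of its generic fibre: every real Mori fibre structure is defined over the base, and every real birational self-map is fibre-wise. The fibre may have any dimension and index, the base may have any dimension, and nothing is required of the singular fibres. Twistedness is measured by the boundaries of the images of the real components. We deduce that a rationally connected real variety with many real components has a canonical fibration, and apply the theorem to fibrations into Fano hypersurfaces of every degree $d\geqslant 2$.

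Bibliography: 20 titles.
\end{quote}

\section*{Introduction}

{\bf 0.1. Fibre spaces with a rigid base.} A Fano fibre space which is twisted enough is expected to have no birational maps to Mori fibre spaces except those coming from its generic fibre. Sarkisov proved this for conic bundles \cite{Sar}. Pukhlikov \cite{P14} proved it over higher-dimensional bases when every fibre satisfies strong canonicity conditions, which force the fibres to be birationally superrigid. Such proofs rest on a detailed knowledge of the birational geometry of the fibre, and for most Fano varieties that knowledge is not available.

In this paper the principle is established for arbitrary fibres over the field of real numbers. Varieties are geometrically integral, and rational connectedness is meant geometrically. Unless another field is named, {\it all varieties and maps are defined over $\R$.}

A {\it rationally connected fibre space} is a surjective morphism $\pi\colon V\to S$ of projective varieties with rationally connected generic fibre $V_\eta$. It has {\it fibre degree at most $N$} if $V_\eta$ is birational over $\R(S)$ to a projective variety of degree at most $N$. By Birkar's theorem \cite{B21}, if $V_\eta$ is a Fano variety with canonical singularities, then the fibre degree is bounded in terms of $\dim V$. This applies to every Mori fibre space.

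Let $V$ and $S$ be non-singular. For each connected component $\Omega$ of $V(\R)$ take the boundary of $\pi(\Omega)$ in $S(\R)$. The divisorial components of the Zariski closures of these boundaries are called {\it walls}, and their reduced sum is denoted by $\Theta_S$. After blowing up $S$ and $V$ we obtain a base $S^+$ on which $\Theta_{S^+}$ has simple normal crossings. For $0<\varepsilon\leqslant\frac13$ we call $V/S$ {\it $\varepsilon$-twisted} if the class
$$
K_{S^+}+\varepsilon\,\Theta_{S^+}
$$
is pseudoeffective. This depends only on the extension $\R(V)/\R(S)$ (see subsections 1.1 and 1.2), so it makes sense for singular $V$ and $S$ too.

{\bf Theorem 1.} {\it For all $n,N$ there is $\varepsilon=\varepsilon(n,N)\in(0,\frac13]$ with the following property. Let $\pi\colon V\to S$ and $\pi'\colon V'\to S'$ be real rationally connected fibre spaces of dimension $n$ and fibre degree at most $N$. If $V/S$ is $\varepsilon$-twisted, then for every birational map $\chi\colon V\dashrightarrow V'$ there is a dominant rational map $\beta$ making the diagram}
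$$
\begin{array}{rcccl}
 & V & \stackrel{\chi}{\dashrightarrow} & V' & \\
\pi & \downarrow & & \downarrow & \pi' \\
 & S & \stackrel{\beta}{\dashleftarrow} & S' &
\end{array}
$$
{\it commutative.}

The map $\beta$ need not be birational, because the generic fibre may have fibrations of its own.

{\bf Corollary 1.} {\it There is $\varepsilon=\varepsilon(n)>0$ such that the following holds for every $\varepsilon$-twisted $n$-dimensional fibre space $V/S$ whose generic fibre is a Fano variety with canonical singularities.

{\rm (i)} The projection $\pi$ factors rationally through the base of every Mori fibre space birational to $V$, and more generally of every such fibre space with a canonical Fano generic fibre. In particular, if $\dim S>0$, then $V$ is not birational to a Fano variety with canonical singularities.

{\rm (ii)} Every birational self-map of $V$ is fibre-wise, so that there is an exact sequence}
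$$
1\to\Bir V_\eta\to\Bir V\to\Bir S.
$$

Two features of Theorem 1 cannot be dropped.

{\bf Example 0.1.} The constant has to depend on $N$. Let $X$ be a non-singular projective model of the surface $y^2+z^2=-\prod_{j=1}^{2k}(t-j)$, and let $x$ be a coordinate on $\PP^1$. The function $s=t+1/(2+2x^2)$ defines a pencil of geometrically rational surfaces on $X\times\PP^1$ with $2k$ walls. However large $k$ is, $s$ is not constant on the fibres of the Mori fibre space $X\times\PP^1\to X$.

{\bf Remark 0.1.} The map $\chi$ has to be real. A pencil of quadrics can have any number of walls, and it is rational over $\C$. The present paper does not settle the corresponding problem for complex birational maps and fibres of arbitrary index. Nor does it give numerical values for the constants.

\vspace{0.2cm}
{\bf 0.2. Varieties with many real components.} Over the line the hypothesis can be made purely topological.

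{\bf Corollary 2.} {\it There is a number $C(n)$ such that the claims of Corollary 1 hold for every non-singular $n$-dimensional fibre space $V/\PP^1$ with Fano generic fibre for which $V(\R)$ has more than $C(n)$ connected components.}

The method also produces a fibration when none is given.

{\bf Theorem 2.} {\it For every $n$ and $\delta\in(0,\frac13]$ there is a number $C(n,\delta)$ with the following property. To every non-singular projective real $n$-fold $V$ one can attach a dominant rational map $\gamma\colon V\dashrightarrow Z$ with rationally connected generic fibre, such that:

{\rm (i)} every birational map $V\dashrightarrow V'$ induces a birational map $Z\dashrightarrow Z'$;

{\rm (ii)} $\gamma$ factors through the base of every Mori fibre space birational to $V$;

{\rm (iii)} $V/Z$ is $\delta$-twisted;

{\rm (iv)} the fibre of $\gamma$ over a Zariski general real point meets at most $C(n,\delta)$ components of $V(\R)$.

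In particular, if $V$ is rationally connected and $V(\R)$ has more than $C(n,\delta)$ components, then $0<\dim Z<n$, and the whole group $\Bir V$ preserves a non-trivial fibration.}

\vspace{0.2cm}
{\bf 0.3. Fibrations into Fano hypersurfaces of any index.} Fix $m\geqslant1$ and $2\leqslant d\leqslant M$. A non-singular hypersurface $V\subset\PP^M\times\PP^m$ of bidegree $(d,l)$ is fibred over $\PP^m$ into Fano hypersurfaces with anticanonical sheaf ${\cal O}(M+1-d)$.

{\bf Theorem 3.} {\it There is $l_0=l_0(M,m)$ such that for $l\geqslant l_0$ the following holds.

{\rm (i)} If $m\geqslant2$, there is a non-empty Zariski open set ${\cal F}_{\rm reg}$ of hypersurfaces of bidegree $(d,l)$ with this property: the claims of Corollary 1 hold for every real $V\in{\cal F}_{\rm reg}$ such that some component of $V(\R)$ does not map onto $\PP^m(\R)$.

{\rm (ii)} For every $m\geqslant1$ the claims of Corollary 1 hold on a non-empty set of real hypersurfaces of bidegree $(d,l)$ which is open in the Euclidean topology.

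{\rm (iii)} They hold for the generic hypersurface of bidegree $(d,l)$, over the field generated over $\Q$ by its coefficients.}

For comparison, the theorem on these hypersurfaces in \cite{P14} holds over $\C$ and has an explicit bound for $l$. It requires $d=M\geqslant10$, and bounds $m$ by roughly $\frac12M^2$.

\vspace{0.2cm}
{\bf 0.4. The structure of the paper.} In \S1 we prove Theorems 1 and 2 and the corollaries, assuming one boundedness statement, Proposition 1.1. In \S2 we prove Theorem 3. Proposition 1.1 is proved in \S3.

The idea is the following. Walls are defined on every rational quotient of $V$, and they depend only on function fields. On $V$ itself there are none. When one quotient is mapped to another by a map of bounded degree, and its walls have bounded degree, the new walls have bounded degree too. This allows us to run a Sarkisov-type argument on each quotient, with the walls as a boundary, and to push a hypothetical non-fibre-wise structure down to $S$, where it cannot exist.

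\vspace{0.2cm}
{\bf 0.5. Historical remarks.} For surfaces, the last claim of Theorem 2 and Corollary 2 go back to Comessatti \cite{Com} and Iskovskikh \cite{Isk}. Koll\'ar studied real threefolds by means of the minimal model program \cite{Kol}. Benoist and Pirutka applied Sarkisov's theorem to real conic bundles \cite{BP}. Our twistedness condition is modelled on Sarkisov's condition $|4K_S+\Delta|\neq\emptyset$, with the walls in place of the discriminant. The results of \cite{P14} were extended in \cite{P15,P21,P23} to further classes of fibres of index one.

The broken line of subsection 1.3 is taken from the proof of the Sarkisov program by Hacon and McKernan \cite{HM}. The use of Birkar's boundedness theorem to control Sarkisov links in all dimensions follows Blanc, Lamy and Zimmermann \cite{BLZ}. A boundary defined on all birational models at once is used in \cite{Chan} for the ramification of a Brauer class. What we add is the system of real walls, its behaviour under projections (Lemma 3.1), and the descent of subsection 1.4.

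\section{Rigidity of the base}

We first attach walls to all subfields of the function field (subsection 1.1) and describe Fano fibrations by adjoint divisors (subsection 1.2). We then compare two such fibrations (subsection 1.3) and carry out the descent (subsection 1.4). Theorems 1 and 2 follow in subsection 1.5.

Fix a non-singular projective real $n$-fold $V$ and set $\K=\R(V)$. A {\it subfield} always means a field between $\R$ and $\K$ which is algebraically closed in $\K$. A proper inclusion of subfields lowers the transcendence degree. For subfields $F\subset E$, a {\it model} of $E/F$ is an $F$-variety with function field $E$.

\vspace{0.2cm}
{\bf 1.1. Walls.} We use the standard properties of semialgebraic sets \cite{BCR}. Let $T$ be a non-singular model of $E/\R$, not necessarily projective, and let $f\colon V\dashrightarrow T$ be the natural map. Choose a dense Zariski open set $V^\circ$ on which $f$ is a smooth morphism. For a component $\Omega$ of $V(\R)$, let
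$$
\Omega_T\subset T(\R)
$$
be the Euclidean closure of the open set $f(\Omega\cap V^\circ)$. It is semialgebraic. It does not depend on $V^\circ$, because $\Omega\cap V^\circ$ is dense in $\Omega$.

For the same reason, if $g\colon T\to T_1$ is a morphism of non-singular models induced by an inclusion of subfields, then
\begin{equation}\label{push}
\Omega_{T_1}=\overline{g(\Omega_T)}.
\end{equation}
The formation of $\Omega_T$ also commutes with restriction to Zariski open subsets.

{\bf Definition 1.1.} A prime divisor $P\subset T$ is a {\it wall} if, for some $\Omega$, the intersection of $P$ with the boundary of $\Omega_T$ is Zariski dense in $P$.

These boundaries have dimension less than $\dim T$, so $T$ has finitely many walls. Two non-singular models on which a valuation is a divisor are isomorphic near its generic point. Hence being a wall is a property of the valuation. For a normal model $Z$ of $E/F$ we may therefore define $\Theta_Z$ as the sum of the prime divisors whose valuations are walls. Spreading $Z$ out over a model of $F/\R$ shows that the sum is finite.

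{\bf Lemma 1.1.} {\it {\rm (i)} If a non-singular model $T$ of $E/\R$ has no walls, then each $\Omega_T$ is a union of connected components of $T(\R)$.

{\rm (ii)} The field $\K$ has no walls.}

{\bf Proof.} (i) The boundary of $\Omega_T$ has codimension at least two, so it disconnects no component of $T(\R)$. Its complement in a component thus lies inside $\Omega_T$ or outside $\Omega_T$. Since $\Omega_T$ is the closure of an open set, the same holds for the whole component.

(ii) After removing a subset of codimension two from a non-singular model $T$ of $\K$, we have a birational morphism $h\colon T\to V$. Then $\Omega_T=h^{-1}(\Omega)$ is open and closed. Q.E.D.

A birational map of non-singular projective real varieties identifies their real components, as the proof of (ii) shows. So the walls of all subfields depend on $\K$ only.

\vspace{0.2cm}
{\bf 1.2. Adjoint divisors.} We need two results of the minimal model program for projective varieties over a field of characteristic zero.

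(M1) Let $(Z,\Delta)$ be a $\Q$-factorial klt pair with $\Delta$ a big $\Q$-divisor and $K_Z+\Delta$ pseudoeffective. Then the minimal model program with scaling ends with a model on which $K+\Delta$ is semiample. See \cite{BCHM}, and \cite{LM} for non-closed fields.

(M2) Let $\Delta_1,\dots,\Delta_k$ be big klt $\Q$-boundaries on a non-singular $Z$. Then their convex combinations $\Delta$ with $K_Z+\Delta$ pseudoeffective form a rational polytope. See \cite{BCHM,CL}; this can be checked over the algebraic closure.

A {\it good model} of $E/F$ is a non-singular projective model $Z$ on which $\Theta_Z$ has simple normal crossings. Any finite set of projective models is dominated by a good one.

The letters $b,c$ will denote rational numbers in $(0,\frac13]$. On a good model the pair $(Z,b\Theta_Z)$ is terminal. So for a morphism $p\colon Z'\to Z$ of good models we have
\begin{equation}\label{pull}
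K_{Z'}+b\Theta_{Z'}=p^*(K_Z+b\Theta_Z)+R,
\end{equation}
with $R$ effective and exceptional. We call $E/F$ {\it $c$-twisted} if $K_Z+c\Theta_Z$ is pseudoeffective. By (\ref{pull}) this does not depend on the good model. A $c$-twisted extension stays twisted when $c$ increases, and $F/F$ is always twisted.

An {\it adjoint divisor with coefficient $b$} on a good model is a divisor
$$
D=K_Z+b\Theta_Z+A,
$$
where $A$ is a big semiample $\Q$-divisor. We choose $A$ in its $\Q$-linear equivalence class so that $b\Theta_Z+A$ is a simple normal crossing boundary with coefficients at most $\frac13$. The pair is then $\frac23$-lc, that is, all its log discrepancies are at least $\frac23$. On a higher good model we replace $A$ by $p^*A$. By (\ref{pull}) this does not change the sections of sufficiently divisible multiples of $D$.

If $D$ is pseudoeffective, it is $\Q$-effective by (M1). Its {\it Iitaka field} $I(D)$ is the algebraic closure in $E$ of the field generated over $F$ by the ratios of sections of multiples of $D$. Thus $I(D)=E$ exactly when $D$ is big. Multiplication by a section shows that
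\begin{equation}\label{mon}
I(D')\subset I(D)\quad\mbox{if $D-aD'$ is $\Q$-effective for some rational $a>0$.}
\end{equation}

{\bf Definition 1.2.} An extension $E/L$ is a {\it $c$-step} if a good model of $E/L$ carries an adjoint divisor with coefficient at least $c$ and Iitaka dimension zero. An extension $E/F$ is {\it $c$-tame} if there is a chain of $c$-steps $E=E_0\supset E_1\supset\dots\supset E_k=F$, $k\geqslant0$.

Both properties persist when $c$ decreases.

{\bf Example 1.1.} Suppose that $\K/L$ has a Fano model $X$ with canonical singularities, and let $p\colon Z\to X$ be a resolution. Then $\Theta_Z=0$, and $K_Z+p^*(-K_X)$ is effective and exceptional. Hence $\K/L$ is a $\frac13$-step.

{\bf Lemma 1.2.} {\it {\rm (i)} Let $D$ be a pseudoeffective adjoint divisor for $E/F$ with coefficient $b$, and let $F\subset F'\subset I(D)$ be a subfield. On a sufficiently high model, $D$ restricts to an adjoint divisor for $E/F'$ with the same Iitaka field. In particular, $E/I(D)$ is a $b$-step.

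{\rm (ii)} If $E/L$ is a $c$-step and $F\subset L$, then $L=I(D)$ for a pseudoeffective adjoint divisor $D$ for $E/F$ with coefficient at least $c$.

{\rm (iii)} $E/F$ fails to be $c$-twisted if and only if there is a $c$-step $E/L$ with $F\subset L\neq E$.}

{\bf Proof.} (i) Take a good model with morphisms $Z\to Y\to Y'$ to projective models of $I(D)/F$ and $F'/F$. For sufficiently high models, a multiple of $D$ is the sum of an effective divisor and the pull-back of a big divisor on $Y$. So the pull-back of any Cartier divisor on $Y'$ is dominated by a multiple of $D$. Sections of $jD$ on the generic fibre of $Z\to Y'$ extend to $Z$ after adding such a pull-back. Their ratios therefore lie in $I(D)$. The opposite inclusion is clear.

(ii) Let $Z_L$, $b$, $A_L$ be as in the definition of a step, with $|kA_L|$ free. Choose a good model $Z$ of $E/F$ with a morphism $g\colon Z\to Y$ to a projective model of $L/F$. We may assume that the generic fibre of $g$ dominates $Z_L$, and that a basis of $|kA_L|$ defines a morphism $\psi\colon Z\to\PP^r$. For $H$ ample on $Y$, the divisor
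$$
A=\tfrac1k\psi^*{\cal O}(1)+g^*H
$$
is big and semiample. By (\ref{pull}), $D=K_Z+b\Theta_Z+A$ has Iitaka dimension zero on the generic fibre of $g$. For $H$ sufficiently ample, $D$ minus the pull-back of an ample divisor is $\Q$-effective. Hence $I(D)=L$.

(iii) If there is such a step, then (ii) gives a divisor $K_Z+b\Theta_Z+A$ with $b\geqslant c$ which is not big. So $K_Z+c\Theta_Z$ is not pseudoeffective.

Conversely, suppose that $K_Z+c\Theta_Z$ is not pseudoeffective, and take an ample $A$. The least $\tau$ for which $D=K_Z+c\Theta_Z+\tau A$ is pseudoeffective is positive, and it is rational by (M2). This $D$ is not big, and we apply (i). Q.E.D.

\vspace{0.2cm}
{\bf 1.3. Comparing two steps.} For a subfield $E$ with a non-singular model $T$ over $\R$, let $\nu(E)$ be the least number such that every real point of some dense Zariski open subset of $T$ lies in $\Omega_T$ for at most $\nu(E)$ components $\Omega$. The following statement is proved in \S3, which uses only subsections 1.1 and 1.2.

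{\bf Proposition 1.1.} {\it {\rm (i)} If $\K/F$ has a rationally connected projective model of degree at most $N$, then $\K/F$ is $c$-tame, where $c$ depends only on $n$ and $N$.

{\rm (ii)} There is $\lambda(c)\in(0,c]\cap\Q$, depending only on $n$ and $c$, with the following property. Let $D',D''$ be pseudoeffective adjoint divisors with coefficients at least $c$ on the same good model. Then the extension}
$$
I\left(\tfrac12(D'+D'')\right)\big/\,I(D')
$$
{\it is $\lambda(c)$-tame.

{\rm (iii)} If $\K/F$ is $c$-tame, then its projective models are rationally connected and $\nu(F)$ is bounded in terms of $n$ and $c$.}

{\bf Proposition 1.2.} {\it Let $E/L_0$ and $E/L_1$ be $c$-steps with $L_0,L_1\neq E$. Suppose that $F_0\subset F\subset L_0$ and $F_0\subset L_1$, but $F\not\subset L_1$. Then there are subfields
$$
F_0\subset L'\subset L\subsetneq E,\qquad F\subset L,\quad F\not\subset L',
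$$
such that $E/L$ is a $c$-step and $L/L'$ is $\lambda(c)$-tame.}

{\bf Proof.} By Lemma 1.2, on a common good model $Z$ of $E/F_0$ we have $L_i=I(D_i)$, where $D_i=K_Z+b_i\Theta_Z+A_i$ and $b_i\geqslant c$. Neither $D_i$ is big. Put $b=\min(b_0,b_1)$ and $B_i=(b_i-b)\Theta_Z+A_i$. On the triangle $x_0,x_1\geqslant0$, $x_0+x_1\leqslant1$ consider the divisors
$$
D(x)=K_Z+b\Theta_Z+x_0B_0+x_1B_1.
$$
For rational $x\neq0$ these are adjoint divisors with coefficient at least $c$.

The $B_i$ are big and the $D_i$ are not. Hence on the two coordinate axes $D(x)$ is pseudoeffective only at $(1,0)$ and $(0,1)$. In particular it is not pseudoeffective near the origin. By (M2), the points $x$ with $D(x)$ pseudoeffective form a rational polygon, possibly a segment, which contains the side $x_0+x_1=1$.

On each ray from the origin take the first point of that polygon. These points form a broken line from $(1,0)$ to $(0,1)$ with rational vertices. Bigness is an open condition, so no divisor on the broken line is big.

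The Iitaka field contains $F$ at the first vertex and does not contain it at the last. Choose consecutive vertices, with divisors $D''$ and $D'$, such that $F\subset I(D'')$ and $F\not\subset I(D')$. Set
$$
L=I\left(\tfrac12(D'+D'')\right),\qquad L'=I(D').
$$
By (\ref{mon}), $L$ contains $F$ and $L'$. The midpoint is not big, so $L\neq E$. It remains to apply Lemma 1.2, (i) and Proposition 1.1, (ii). Q.E.D.

\vspace{0.2cm}
{\bf 1.4. The descent.} The next statement is the core of the paper. The field $F_0$ is needed for the induction.

{\bf Proposition 1.3.} {\it For $0\leqslant r\leqslant n$ there is a rational number $\varepsilon_r(c)\in(0,c]$, depending only on $n,r,c$, with the following property. Let $F,F'$ be subfields containing a subfield $F_0$. Suppose that $\K/F$ and $\K/F'$ are $c$-tame, that $\K/F$ has transcendence degree at most $r$, and that $F/F_0$ is $\varepsilon_r(c)$-twisted. Then $F\subset F'$.}

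{\bf Proof.} We use induction on $r$. Define
$$
c_0=c,\qquad c_{j+1}=\lambda(\varepsilon_{r-1}(c_j))\quad(0\leqslant j<r),\qquad\varepsilon_r(c)=c_r.
$$
In particular, $\varepsilon_0(c)=c$. The sequence $c_j$ is non-increasing.

Call a pair of subfields $(E,E')$ a {\it $j$-exit} if $\K/E$ is $c_j$-tame, $E/E'$ is a $c_j$-step, and
$$
F\subset E,\qquad F_0\subset E',\qquad F\not\subset E'.
$$
Suppose that $F\not\subset F'$. In a chain of $c$-steps from $\K$ to $F'$, the first step at which $F$ is lost is a $0$-exit.

We claim that a $j$-exit $(E,E')$ with $E\neq F$ and $j<r$ yields a $(j+1)$-exit $(E_1,E_1')$ with $E_1\subsetneq E$.

Put $e=\varepsilon_{r-1}(c_j)$. The extensions $\K/E$ and $\K/F$ are $c_j$-tame, and the first has transcendence degree at most $r-1$. If $E/F$ were $e$-twisted, the induction hypothesis, with $(F,E,F)$ in place of $(F_0,F,F')$, would give $E\subset F$. So $E/F$ is not $e$-twisted. By Lemma 1.2, (iii) there is an $e$-step $E/L_0$ with $F\subset L_0\neq E$.

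The extension $E/E'$ is an $e$-step as well, and $E'\neq E$. Apply Proposition 1.2 to $L_0$ and $L_1=E'$. We obtain $F_0\subset L'\subset L\subsetneq E$, where $\K/L$ is $e$-tame and $L/L'$ is $c_{j+1}$-tame. Moreover, $F$ lies in $L$ but not in $L'$. In a chain of $c_{j+1}$-steps from $L$ to $L'$, the first step at which $F$ is lost is the required exit. This proves the claim.

Each application of the claim lowers the transcendence degree of $E/F$, which is at most $r$ to begin with. So for some $j\leqslant r$ there is a $j$-exit with $E=F$. By Lemma 1.2, (iii), the extension $F/F_0$ is then not $c_j$-twisted. Since $c_r\leqslant c_j$, this contradicts the hypothesis. Q.E.D.

\vspace{0.2cm}
{\bf 1.5. Proofs of Theorems 1 and 2.} In the setting of Theorem 1, identify $\R(V')$ with $\K$ by means of $\chi$. Put $F=\R(S)$, $F'=\R(S')$ and $F_0=\R$. By Proposition 1.1, (i), both $\K/F$ and $\K/F'$ are $c$-tame with $c=c(n,N)$. For $\varepsilon=\varepsilon_n(c)$, Proposition 1.3 gives $F\subset F'$, and this inclusion is the map $\beta$. Theorem 1 is proved.

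Part (i) of Corollary 1 follows, because the fibre degrees involved are bounded in terms of $n$. For part (ii), apply the theorem to a self-map and to its inverse.

For Corollary 2, let $k$ be the number of walls on $\PP^1$. Their complement in $\PP^1(\R)$ has $\max(k,1)$ components. Each $\pi(\Omega)$ contains one of them, and each of them lies in at most $\nu=\nu(\R(\PP^1))$ of the sets $\pi(\Omega)$. So $V(\R)$ has at most $\nu\max(k,1)$ components. By Example 1.1 and Proposition 1.1, (iii), $\nu$ is bounded in terms of $n$. If there are enough components, then $k\geqslant2/\varepsilon$, and $V/\PP^1$ is $\varepsilon$-twisted.

Now let us prove Theorem 2. Fix a rational $c_0\in(0,\delta]$ and put $c_{i+1}=\varepsilon_n(c_i)$. Call a subfield $F$ an {\it $i$-core} if $\K/F$ is $c_i$-tame and $F/\R$ is $c_{i+1}$-twisted.

If $\K/F$ is $c_i$-tame and $F$ is not an $i$-core, then Lemma 1.2, (iii) gives $L\subsetneq F$ such that $\K/L$ is $c_{i+1}$-tame. Starting from $F=\K$, we therefore reach an $i$-core for some $i\leqslant n$. Take the least $i$ for which an $i$-core $F$ exists, and let $Z$ be a good model of $F/\R$.

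By Proposition 1.3, $F$ is the smallest subfield over which $\K$ is $c_i$-tame. This description depends on $\K$ only, which gives (i). Example 1.1 gives (ii), and the inequality $c_{i+1}\leqslant\delta$ gives (iii). Part (iv) and the rational connectedness of the fibre follow from Proposition 1.1, (iii).

Finally, if $V(\R)$ has more than $C(n,\delta)$ components, then $Z$ is not a point by (iv). If $V$ is rationally connected, then $K_V$ is not pseudoeffective while $\Theta_V=0$, so $F\neq\K$. Q.E.D.

\section{Hypersurfaces of general position}

In this section we prove Theorem 3. We describe the discriminant of a general hypersurface (subsection 2.1), identify it with the divisor of walls (subsection 2.2), and construct real examples (subsection 2.3).

\vspace{0.2cm}
{\bf 2.1. The discriminant.} Let $m\geqslant2$ and $l\geqslant m$. An equation of bidegree $(d,l)$ is a form of degree $d$ on $\PP^M$ whose coefficients $\varphi=(\varphi_1,\dots,\varphi_q)$ are forms of degree $l$ in $s\in\PP^m$. The discriminant $P$ of forms of degree $d$ is an irreducible homogeneous polynomial; let $e$ be its degree. Let $\Delta\subset\PP^m$ be the divisor of $P(\varphi(s))$, so that $\deg\Delta=el$. Put $\mu=e(m+1)$.

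{\bf Lemma 2.1.} {\it For general $\varphi$ the support of $\Delta$ is geometrically irreducible, and $\Delta$ has multiplicity less than $\mu$ at every complex point.}

{\bf Proof.} We work over $\C$. For $s\neq s'$ the linear map $\varphi\mapsto(\varphi(s),\varphi(s'))$ is surjective. So the variety of triples $(\varphi,s,s')$ with $s\neq s'$ and $P(\varphi(s))=P(\varphi(s'))=0$ is irreducible.

Suppose that the generic $\Delta$ had several geometric components. The pairs of points on the same component and the pairs on different components would give two distinct components of $\Delta\times\Delta$ over $\C(\varphi)$. Neither lies in the diagonal, as $\dim\Delta\geqslant1$. This is a contradiction.

After a linear change of coordinates and scaling, $P$ is monic of degree $e$ in its first variable. Fix a point $s$, a line through $s$ with local parameter $t$, and the forms $\varphi_2,\dots,\varphi_q$. On the line,
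$$
P(\varphi)=\prod_{i=1}^e(\varphi_1(t)-\rho_i(t)),
$$
where the $\rho_i$ are fixed Puiseux series. If the product has order at least $\mu$, then some factor has order at least $m+1$. This leaves finitely many possibilities for the $m$-jet of $\varphi_1(t)$, which is a condition of codimension $m+1$. Since $s$ depends on $m$ parameters, a general $\varphi$ has no such point. Q.E.D.

Let ${\cal F}_{\rm reg}$ be a non-empty Zariski open set of non-singular hypersurfaces on which Lemma 2.1 holds.

\vspace{0.2cm}
{\bf 2.2. The walls.} Let $V\in{\cal F}_{\rm reg}$ be as in part (i) of Theorem 3. Outside $\Delta$ the projection is smooth and proper, so the sets $\pi(\Omega)$ are open and closed there. Hence every wall lies in $\Delta$. Since $\PP^m(\R)$ is connected and some $\pi(\Omega)$ is a proper subset, there is a wall by Lemma 1.1. Therefore $\Delta=a\Theta_{\PP^m}$ with $1\leqslant a<\mu$.

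Take $\varepsilon=\varepsilon(M+m-1)$ from Corollary 1 and put $B=\frac{\varepsilon}{\mu}\Delta$. Then $B\leqslant\varepsilon\Theta_{\PP^m}$. Also $B$ has multiplicity less than one everywhere, so the pair $(\PP^m,B)$ is canonical. On a good model $p\colon S^+\to\PP^m$ we get
$$
K_{S^+}+\varepsilon\Theta_{S^+}\geqslant K_{S^+}+p^{-1}_*B\geqslant p^*(K_{\PP^m}+B).
$$
Since $\deg B=\varepsilon l/(m+1)$, the last class is pseudoeffective for $l\geqslant(m+1)^2/\varepsilon$. This proves part (i).

\vspace{0.2cm}
{\bf 2.3. Real examples.} Now let $m\geqslant1$ and $k=\lfloor l/2\rfloor$. Put
$$
g(s)=-\prod_{j=1}^k\left((s_1-3js_0)^2+s_2^2+\dots+s_m^2-s_0^2\right).
$$
The set $\{g\geqslant0\}$ consists of $k$ disjoint balls in the chart $s_0\neq0$. Consider the form of bidegree $(d,l)$
$$
s_0^{l-2k}x_0^{d-2}\left[(s_0^2+\dots+s_m^2)^k(x_1^2+\dots+x_M^2)-g(s)x_0^2\right].
$$
The real zeros of the bracket form $k$ compact non-singular hypersurfaces, one over each ball, and they do not meet $\{s_0x_0=0\}$. By transversality they persist under a small perturbation of the whole form. So every nearby non-singular $V$ has at least $k$ real components which do not cover $\PP^m(\R)$. Part (ii) now follows from part (i) if $m\geqslant2$, and from Corollary 2 if $m=1$.

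The open set just obtained contains a form whose coefficients are algebraically independent over $\Q$. This embeds the field of definition of the generic hypersurface into $\R$. Birational maps, and the property of having a canonical Fano generic fibre, are preserved by extension of scalars. Whether one rational map factors through another can be checked after such an extension. This proves part (iii). Q.E.D. for Theorem 3.

\section{Boundedness}

In this section we prove Proposition 1.1. The real topology enters in subsection 3.1, and Birkar's theorems in subsection 3.2. In subsection 3.3 we bound a pair of nested Iitaka fibrations, and in subsection 3.4 we divide a bounded extension into steps.

The word {\it bounded} means bounded in terms of $n$ and of the constants in the statement at hand. The algebraic closure of any subfield is abstractly isomorphic to $\C$, so geometric bounds do not depend on the subfield.

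We use some elementary facts about a variety of bounded degree in an affine or projective space of bounded dimension over a subfield $F$.

\begin{itemize}
\item It is defined by equations of bounded degree. It is the fibre over an $F$-point of one of finitely many families defined over $\Q$.
\item Its singular locus, and any proper closed subset of bounded degree, lies on a hypersurface of bounded degree over $F$ which does not contain the variety. The complement of that hypersurface is an affine variety of bounded degree.
\item A rational map from it to a projective space of bounded dimension has a graph of bounded degree if and only if it is given by polynomials of bounded degree.
\end{itemize}

\vspace{0.2cm}
{\bf 3.1. Walls under a projection.}

{\bf Definition 3.1.} An extension $E/F$ has {\it complexity at most $N$} if it has a non-singular closed model $U\subset\A^N_F$ of degree at most $N$ with $\Theta_U=0$. A triple $F\subset L\subset E$ has {\it complexity at most $N$} if $U$ can be chosen so that, in addition, $L$ is generated over $F$ by some of the coordinates.

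{\bf Lemma 3.1.} {\it If $F\subset L\subset E$ has complexity at most $N$, then $L/F$ has bounded complexity.}

{\bf Proof.} Write the coordinates as $(z,w)$, where $z=(z_1,\dots,z_a)$ generates $L$. As a set, $U$ is defined by $\binom{2N}{N}$ equations of degree at most $N$. Let $\A^q$ be the space of coefficients of such systems. Let
$$
{\cal U}\subset\R^q\times\R^a\times\R^{N-a}
$$
be the set of all real systems together with their real solutions.

By Hardt's theorem \cite[Theorem 9.3.2]{BCR}, there is a finite semialgebraic partition of $\R^q\times\R^a$ such that the projection of ${\cal U}$ is a topologically trivial bundle over each piece. Choose real polynomials $h_1,\dots,h_k$ whose signs determine the piece containing a point. They depend only on $N$ and $a$.

Let $u\in\A^q(F)$ be the system defining $U$, and let $Y\subset\A^a_F$ be the closure of the projection of $U$. It is a model of $L/F$ of degree at most $N$. Let $h$ be the product of those $h_j(u,z)$ which do not vanish identically on $Y$, and of a polynomial of bounded degree which vanishes on the singular locus of $Y$ but not on $Y$. Then $Y^\circ=Y\cap\{h\neq0\}$ is a non-singular affine variety of bounded degree. We show that it has no walls.

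Spread $U$ and $Y^\circ$ out to varieties $U_B$ and $Y_B^\circ$ over a non-singular affine model $B$ of $F/\R$. After shrinking $B$ we may assume that:
\begin{itemize}
\item $u$ is regular on $B$, and $U_B$ is the zero set of the system $u$;
\item $U_B$ and $Y_B^\circ$ are non-singular;
\item $U_B$ has no walls, since none of its finitely many walls dominates $B$.
\end{itemize}

On $Y^\circ_B$ each $h_j(u,z)$ is either identically zero or nowhere zero. So all their signs are constant on any component $G$ of $Y_B^\circ(\R)$, and $U_B(\R)$ is a trivial bundle over $G$. By Lemma 1.1 each $\Omega_{U_B}$ is open and closed. Its projection therefore contains $G$ or misses $G$. By (\ref{push}), applied over $Y^\circ_B$, the set $\Omega_{Y_B^\circ}$ is a union of components and has no boundary. Q.E.D.

{\bf Lemma 3.2.} {\it If $E/F$ has complexity at most $N$, then $\nu(F)\leqslant C\nu(E)$ with $C$ bounded.}

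{\bf Proof.} Take $U_B\to B$ as above. Each component of $U_B(\R)$ is Zariski dense, and each $\Omega_{U_B}$ is a union of components. So a component lies in at most $\nu(E)$ of these sets and misses the others. The real fibres of $U_B\to B$ have a bounded number $C$ of components, again by Hardt's theorem.

Taking the closure of a semialgebraic set adds a set of smaller dimension. Hence, by (\ref{push}), a Zariski general real point of $B$ lies in $\Omega_B$ only if its fibre meets $\Omega_{U_B}$. This happens for at most $C\nu(E)$ components $\Omega$. Q.E.D.

\vspace{0.2cm}
{\bf 3.2. Varieties of Fano type.} We use the following theorems of Birkar, over $\C$ and in a fixed dimension.

(B1) The projective varieties $X$ which admit a big boundary $\Delta$ with $(X,\Delta)$ $\frac23$-lc and $K_X+\Delta\sim_\Q0$ form a bounded family \cite[Corollary 1.2]{B21}.

(B2) For $\frac23$-lc Fano varieties, a bounded multiple of $-K$ defines a birational map \cite[Theorem 1.2]{B19}. In particular, $\vol(-K)$ is bounded away from zero.

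{\bf Lemma 3.3.} {\it Let $X$ be a normal projective variety of dimension $e\leqslant n$ over a subfield $F$ or its algebraic closure, with $K_X$ $\Q$-Cartier. Suppose that $(X,\Delta)$ is $\frac23$-lc, $\Delta$ is big and $K_X+\Delta\sim_\Q0$. Then $\vol(-K_X)$ is bounded. Moreover, there is a very ample divisor $H$ over the ground field such that $H^e$ and $-K_X\cdot H^{e-1}$ are bounded, and $-aK_X-H$ is big for a bounded integer $a$.}

{\bf Proof.} The case $e\leqslant1$ is clear. Let $e\geqslant2$, and work first over the algebraic closure. By (B1) there is a very ample $H$ of bounded degree. Adjunction on a general curve section gives
$$
\sigma:=-K_X\cdot H^{e-1}\leqslant(e-1)H^e+2.
$$
On a normal projective $k$-fold, an effective divisor of degree at most $t$ has multiplicity at most $t$ at a non-singular point. So a Weil divisor of degree at most $t$ has at most $\binom{t+k}{k}$ independent sections. In particular, $\vol(-K_X)\leqslant\sigma^e$.

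The anticanonical model of $X$ exists: it is the ample model of $K_X+(1+t)\Delta$ for small $t>0$. With the image of $\Delta$ it is crepant to $(X,\Delta)$, so it is a $\frac23$-lc Fano variety. By (B2), $\vol(-K_X)\geqslant v$ for some $v=v(n)>0$.

Restrict $j$ times to a general member of $|H|$ and use the above estimate for sections. This gives
$$
h^0(-jaK_X-jH)\geqslant\frac{v(ja)^e}{e!}-j\,\frac{(ja\sigma)^{e-1}}{(e-1)!}-o(j^e).
$$
So $-aK_X-H$ is big as soon as $a>e\sigma^{e-1}/v$.

It remains to descend $H$ to $F$. The geometric Picard group of a variety of Fano type is a lattice, and here its rank is bounded by (B1). The Galois group acts on it through a finite group, whose order is bounded by Minkowski's theorem. Let $H'$ be the sum of the $r$ classes in the orbit of $H$. It is invariant and very ample, and $-raK_X-H'$ is big. Hence $(H')^e\leqslant(ra)^e\vol(-K_X)$, and so $h^0(H')$ is bounded. The obstruction to defining $H'$ over $F$ is the Brauer class of the Severi--Brauer variety $|H'|$, which is killed by $h^0(H')$. A bounded multiple of $H'$ has all the required properties. Q.E.D.

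\vspace{0.2cm}
{\bf 3.3. Nested Iitaka fibrations.}

{\bf Proposition 3.1.} {\it Let $D',D''$ be pseudoeffective adjoint divisors with coefficients at least $c$ on a good model $Z$ of $E/F$. Put $L'=I(D')$ and $L=I(\frac12(D'+D''))$. Then the triple $L'\subset L\subset E$ has bounded complexity, and the projective models of $E/L'$ are rationally connected.}

{\bf Proof.} Put $D_t=(1-t)D'+tD''$. By (\ref{mon}), $I(D_t)=L\supset L'$ for all rational $t\in(0,1)$. By Lemma 1.2, (i) we may assume that $F=L'$. Then $D'=K_Z+\Delta'$ has Iitaka dimension zero.

By (M1), a $D'$-minimal model program ends with a model on which $D'\sim_\Q0$. For small $t>0$ its steps are also steps of a $D_t$-program. Fix such a $t$, and continue the $D_t$-program up to a minimal model $X$. The additional steps are crepant for $D'$, since $D'\sim_\Q0$. So the image $\Delta$ of $\Delta'$ on $X$ is big, the pair $(X,\Delta)$ is $\frac23$-lc, and $K_X+\Delta\sim_\Q0$. In particular $X$ is of Fano type, hence rationally connected \cite{Zh}.

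On $X$ the divisor $D_t$ is semiample. It defines a morphism with connected fibres $g\colon X\to Y$, where $F(Y)=L$.

Embed $X$ by the divisor $H$ of Lemma 3.3. The map $Z\dashrightarrow X$ extracts no divisors, so $c\Theta_X\leqslant\Delta$. Therefore
$$
\deg\Theta_X\leqslant c^{-1}(-K_X\cdot H^{e-1}),\qquad e=\dim X,
$$
is bounded.

We show next that $L$ is generated by a bounded number of functions of bounded degree on $X$. This is clear if $L=E$. Otherwise let $W$ be a general geometric fibre of $g$, of dimension $k\geqslant1$. The pair $(W,\Delta|_W)$ satisfies the hypotheses of Lemma 3.3, and $(-aK_X-H)|_W$ is big. Hence
$$
\deg W\leqslant a^k\vol(-K_W)
$$
is bounded.

Consider the Chow variety of $k$-cycles of that degree on $X$, and a geometric irreducible component $Y'$ containing the general fibres of $g$. A general cycle in $Y'$ is irreducible and reduced. It has intersection number zero with $g^*A\cdot H^{k-1}$ for $A$ ample on $Y$, so it lies in a fibre. It also meets the preimage of the open set over which the fibres are integral of dimension $k$. So it is a fibre. Thus $Y'$ is defined over $F$ and is birational to $Y$, and the graph of $X\dashrightarrow Y'$ is a component of the incidence variety.

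The Chow variety and its incidence variety are given by equations of bounded degree in spaces of bounded dimension. So the graph has bounded degree, and $X\dashrightarrow Y'$ is given by forms of bounded degree.

Finally, remove from $X$ a hypersurface of bounded degree which contains the singular locus, the divisor $\Theta_X$ and the zeros of the denominators of the generators of $L$. Adding these generators to the coordinates gives the required affine model. Q.E.D.

\vspace{0.2cm}
{\bf 3.4. From bounded complexity to tameness.}

{\bf Proposition 3.2.} {\it If $E/F$ has complexity at most $N$ and its projective models are rationally connected, then $E/F$ is $c$-tame for some $c$ depending only on $n$ and $N$.}

{\bf Proof.} We use induction on the transcendence degree $e$, for all $N$ at once. The case $e=0$ is trivial. Let $e\geqslant1$, and let $U$ be as in Definition 3.1.

In each family containing such varieties $U$, choose a non-singular projective compactification of the generic fibre with simple normal crossing boundary. Spread it out over an open subset of the parameter space, and repeat on the complement. By Noetherian induction, $U$ has such a compactification $Z$ over $F$, with $Z$ and its boundary of bounded degree. The divisor $\Theta_Z$ is part of the boundary, so $Z$ is a good model.

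Consequently $(Z,\Theta_Z)$ is the fibre over an $F$-point of one of finitely many polarized log smooth families $({\cal Z},{\cal T},{\cal A})\to{\cal B}$ over $\Q$. We may assume that ${\cal B}$ is integral and that all fibres are rationally connected.

On the generic fibre of such a family $K$ is not pseudoeffective. Choose a rational $b\in(0,\frac13]$ for which $K+b{\cal T}$ is not pseudoeffective there. Let $D=K+b{\cal T}+\tau{\cal A}$, where $\tau$ is the pseudoeffective threshold; it is rational by (M2). By (M1), the generic fibre has a minimal model with a contraction $g$ onto a normal variety of dimension less than $e$. On a common resolution, with morphisms $p$ to the generic fibre and $q$ to the minimal model, we have
$$
p^*D\sim_\Q q^*g^*A+R,
$$
where $A$ is ample and $R$ is effective and $q$-exceptional.

These data and their properties spread out over a dense open subset of ${\cal B}$. On each fibre over that subset, $D$ is pseudoeffective and its Iitaka fibration is the specialization of one fixed rational map. Apply Noetherian induction to the complement.

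We obtain on $Z$ a pseudoeffective adjoint divisor $D$ whose coefficient $b$ lies in a fixed finite set. Its Iitaka field $L\neq E$ is generated by a bounded number of functions of bounded degree. By Lemma 1.2, $E/L$ is a $b$-step. The triple $F\subset L\subset E$ has bounded complexity, so $L/F$ has bounded complexity by Lemma 3.1. Its models are dominated by $Z$, hence rationally connected, and the induction hypothesis applies to $L/F$. Q.E.D.

\vspace{0.2cm}
{\bf 3.5. Proof of Proposition 1.1.} (i) The field $\K$ has no walls, so $\K/F$ has bounded complexity. Apply Proposition 3.2.

(ii) By Proposition 3.1 and Lemma 3.1, the extension $L/L'$ has bounded complexity and rationally connected models. Apply Proposition 3.2.

(iii) Apply Proposition 3.1 with $D'=D''$ to each of the at most $n$ non-trivial steps in a chain from $\K$ to $F$. Each step has bounded complexity and rationally connected models. By the theorem of Graber, Harris and Starr \cite{GHS}, the total space of a fibration with rationally connected base and general fibre is rationally connected. So the models of $\K/F$ are rationally connected. Since $\nu(\K)\leqslant1$, Lemma 3.2 bounds $\nu(F)$. Q.E.D.

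This completes the proofs of Theorems 1--3.

\end{document}
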